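\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dvol}{d\mathrm{vol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}
\title[Additivity of the renormalized volume]{Additivity of the renormalized volume up to a universal error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the renormalized volume of an acylindrical hyperbolic $3$-manifold on its whole deformation space, up to a universal multiple of the Euler characteristic of the boundary. It is the volume of the structure with geodesic boundary plus the renormalized volume of an explicit quasifuchsian manifold. For any manifold with incompressible boundary we compute, with the same error, the volume of the part of the convex core that is not covered by the boundary subgroups. As consequences we obtain a two-sided form of the Agol--Storm--Thurston inequality and a bounded image theorem for skinning maps with a volume bound linear in the genus.
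\end{abstract}
\maketitle

\section{Introduction}

The renormalized volume $V_R$ assigns a finite number to each convex co-compact structure $M_X$ on a $3$-manifold $M$, and so defines a function on the Teichm\"uller space of $S=\partial M$ \cite{KS08}. When $S$ is incompressible, Vargas Pallete \cite{VP17} and, independently, Bridgeman, Brock and Bromberg \cite{BBB19} proved that its infimum is
\[
v(M)=\frac{v_3}{2}\Vert DM\Vert ,
\]
the value found by Storm \cite{Sto07} for the volume $V_C$ of the convex core. Here $\Vert DM\Vert$ is the Gromov norm of the double and $v_3$ is the volume of the regular ideal tetrahedron. The proof in \cite{VP17} rests on the additivity of $V_R$ along degenerations of bounded volume. This article shows that additivity survives at any distance from the infimum, up to an error $O(|\chi(S)|)$ whose implied constant is \emph{universal}.

Our first result (Theorem \ref{thm:inner}) holds whenever $S$ is incompressible. Remove from the convex core of $M_X$ the images of the convex cores of the boundary subgroups, and call what remains $I(M_X)$. Then for every $X$,
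\begin{equation}\label{eq:intro1}
\vol I(M_X)=v(M)+O(|\chi(S)|).
\end{equation}
For the main result (Theorem \ref{thm:main}) let $M$ be acylindrical. Let $Y$ be the boundary of its structure with totally geodesic boundary, let $\sigma$ be its skinning map, and write $Q(\cdot,\cdot)$ for quasifuchsian manifolds. Then for every $X$,
\begin{align}
V_R(M_X)&=v(M)+V_R(Q(Y,X))+O(|\chi(S)|),\label{eq:intro2}\\
V_C(Q(Y,\sigma(X)))&=O(|\chi(S)|).\label{eq:intro3}
\end{align}
Thus, up to the error term, the interior of $M$ affects $V_R$ only through the number $v(M)$ and the point $Y$. The order of the error is optimal. It follows (Theorem \ref{thm:closed}) that if a closed manifold $N$ is obtained by gluing acylindrical pieces $M$ along a surface $\Sigma$, and $Y_\pm$ are the structures that the geodesic boundaries induce on $\Sigma$, then
\begin{equation}\label{eq:intro4}
\vol N=v(M)+V_R(Q(Y_-,Y_+))+O(|\chi(\Sigma)|).
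\end{equation}

Agol, Storm and Thurston \cite{AST07} proved that $\vol N\geq v(M)$ for any incompressible $\Sigma$. Formula \eqref{eq:intro4}, and the closed version of \eqref{eq:intro1}, identify the volume that their inequality leaves out. The closest predecessor of \eqref{eq:intro2} is \cite{BBB23}, which bounds $V_R(M_X)-v(M)$ below by a linear function of the Weil--Petersson distance, with non-effective constants depending on $S$. The gluing models of \cite{BMNS16} are bilipschitz, and assume bounded combinatorics and a finite list of pieces. An exactly additive correction of $V_R$ appears in \cite{VP19}, but it has to be evaluated at the solution of the gluing problem. Estimate \eqref{eq:intro3} is a quantitative form of Thurston's bounded image theorem. Minsky asked for a bound on the Teichm\"uller diameter of the skinning image in terms of $S$ alone; see \cite{Ken10,KM14,BKM21,LZ24}. Our bound is for volume and does not address the Teichm\"uller metric. We do not treat manifolds with cusps.

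The strategy is to express all of these volumes as values of bounded cocycles, which makes them insensitive to thin parts and to the genus. Section \ref{sec:background} fixes notation and lists the results we quote. Section \ref{sec:pairing} pairs a bounded cocycle with a hyperbolic structure on $S$. Section \ref{sec:smear} bounds this pairing by a version of the smearing argument of Gromov and Thurston \cite{Gro82,Thu79} that keeps the sharp constant and controls the boundary term. Section \ref{sec:inner} proves \eqref{eq:intro1} and shows that the boundary subgroups of an acylindrical manifold overlap very little. Section \ref{sec:extension} extends the volume cocycle of a quasifuchsian manifold from $S$ to $M$. The use of such cocycles follows Soma \cite{Som97}, and the idea of extending by a sum over projections is due to Hull and Osin \cite{HO13} and to Frigerio, Pozzetti and Sisto \cite{FPS15}. What we add is that the extension can be combined with the volume cocycle of $M_Y$ without raising the norm above $v_3$. Section \ref{sec:additivity} proves \eqref{eq:intro2} and \eqref{eq:intro3}, and Section \ref{sec:consequences} turns to closed manifolds.

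\section{Background}\label{sec:background}

All manifolds are oriented. Until Section \ref{sec:consequences}, $M$ is a compact connected hyperbolizable $3$-manifold whose boundary $S$ is nonempty, incompressible and contains no torus. We put $\Gamma=\pi_1(M)$ and $\chi=\chi(S)$. The symbol $O(t)$ stands for a quantity of absolute value at most $Ct$, where $C$ depends on nothing at all: neither on $M$, nor on $S$, nor on any hyperbolic structure.

Let $\T(S)$ be the product of the Teichm\"uller spaces of the components of $S$. For $X\in\T(S)$ let $M_X$ be the convex co-compact structure with conformal boundary $X$, and let $C(M_X)$ be its convex core. For $Z,X\in \T(S)$ let $Q(Z,X)$ be the union, over the components of $S$, of the quasifuchsian manifolds with $X$ at the top and the mirror image of $Z$ at the bottom. We abbreviate
\[
V(Z,X)=V_C(Q(Z,X))=V(X,Z).
\]
The covers of $M_X$ associated to the components of $S$ form a manifold $Q(\sigma(X),X)$, and this defines the skinning map $\sigma$. We write $\pi\colon Q(\sigma(X),X)\to M_X$ for the covering map. See \cite{Mar16} for this material.

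We normalize $V_R$ to vanish on Fuchsian manifolds, as in \cite{VP17,BBB19}, and we use the following facts. They apply to quasifuchsian manifolds as well.
\begin{enumerate}
\item[(F1)] The boundary of $C(M_X)$ has area $2\pi|\chi|$ \cite{Thu79}. The nearest point retraction onto it from the conformal boundary, with its hyperbolic metric, has degree one and is $2$-Lipschitz \cite{EMM04}.
\item[(F2)] $|V_R(M_X)-V_C(M_X)|\leq 10|\chi|$ \cite{BC17,BBB19}.
\item[(F3)] $\inf_X V_R(M_X)=v(M)$ \cite{VP17,BBB19}.
\end{enumerate}

The boundary components of the universal cover $\widetilde M$ are indexed by a $\Gamma$-set, and we write $\Gamma_i$ for the stabilizer of the index $i$. Given $X$, they correspond to the components $D_i$ of the domain of discontinuity of $M_X$, which are Jordan domains. Let $H_i\subset\HH^3$ be the convex hull of $\partial D_i$, and let $H_i^+$ be the convex hull of $\overline{D_i}$. Thus $H_i/\Gamma_i$ is a component of the convex core of $Q(\sigma(X),X)$, and $H_i^+$ is the union of $H_i$ with the lift of an end of $M_X$ that faces $D_i$.

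\begin{defi}
The inner part of $M_X$ is
\[
I(M_X)=C(M_X)\setminus\pi\big(C(Q(\sigma(X),X))\big)=\Big(\HH^3\setminus\bigcup_iH_i^+\Big)\Big/\Gamma .
\]
\end{defi}

The manifold $M$ is \emph{acylindrical} if it has no essential annulus. In that case $\Gamma$ acts freely on ordered pairs of distinct indices, and this is the form in which we use the hypothesis. By Thurston's theorem there is then a unique $Y\in\T(S)$ for which $C(M_Y)$ has totally geodesic boundary. Its double is a closed hyperbolic manifold, so $V_C(M_Y)=v(M)$.

\section{Cocycles and families of measures}\label{sec:pairing}

Let $\Gamma$ act on a measurable space $\X$.

\begin{defi}
A cocycle on $\X$ is a bounded, measurable, alternating, $\Gamma$-invariant function $c\colon\X^4\to\mathbb{R}$ such that $\sum_{j=0}^4(-1)^jc(x_0,\ldots,\widehat{x_j},\ldots,x_4)=0$ everywhere. Its supremum norm is $\Vert c\Vert$.
\end{defi}

For example, let $\Gamma$ be a Kleinian group and $\varphi$ a bounded invariant function on $\HH^3$. The integral $\omega_\varphi(x_0,\ldots,x_3)$ of $\varphi\,\dvol$ over the oriented geodesic simplex $[x_0,\ldots,x_3]$ is a cocycle of norm at most $v_3\sup|\varphi|$. We call $\omega=\omega_1$ the \emph{volume cocycle}.

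We extend $c$ multilinearly to finite signed measures, which carry the total variation norm. By the cocycle identity, $c$ vanishes on any four measures of total mass zero. Hence, if $\nu_1,\nu_2,\nu_3$ have mass zero, the number
\[
c[\nu_1,\nu_2,\nu_3]=c(\nu_0,\nu_1,\nu_2,\nu_3)
\]
is the same for all probability measures $\nu_0$. In other words, $c$ is a constant $3$-form on the affine space of measures of mass one.

Let $B$ be a manifold with a homomorphism $\pi_1(B)\to\Gamma$. A \emph{family} on $B$ is a smooth equivariant map $\mu$ from $\widetilde B$ to the probability measures on $\X$. It defines a closed $3$-form on $B$,
\[
c[d\mu,d\mu,d\mu]=\sum_{j,k,l}c[\partial_j\mu,\partial_k\mu,\partial_l\mu]\,dx^j\wedge dx^k\wedge dx^l .
\]
Families exist, and extend from $\partial B$ to $B$, by partitions of unity. An equivariant measurable map $\X\to\X'$ pulls cocycles back without increasing norms and pushes families forward without increasing Lipschitz constants, and the resulting forms agree. The same is true of an equivariant measurable assignment of a probability measure on $\X'$ to each point of $\X$.

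\begin{lem}\label{lem:homotopy}
For families $\mu,\mu'$ put $\mu_t=t\mu+(1-t)\mu'$. Then
\[
c[d\mu,d\mu,d\mu]-c[d\mu',d\mu',d\mu']=d\theta,\qquad \theta=3\int_0^1c[\mu-\mu',d\mu_t,d\mu_t]\,dt .
\]
If both families are $L$-Lipschitz along a submanifold, then $|\theta|=O(\Vert c\Vert L^2)$ on it.
\end{lem}

\begin{proof}
Apply the homotopy formula to the closed form that $\mu_t$ defines on $B\times[0,1]$, and note that $\Vert\mu-\mu'\Vert\leq2$.
\end{proof}

Suppose that $B$ is a closed aspherical $3$-manifold and $\X=\pi_1(B)$. The integral of our form does not depend on the family. Computing it with the barycentric coordinates of a triangulation shows that it is the value of the class of $c$ on $[B]$. Gromov's duality principle \cite{Gro82} therefore reads
\begin{equation}\label{eq:duality}
v_3\Vert B\Vert=\sup_{\Vert c\Vert\leq v_3}\int_Bc[d\mu,d\mu,d\mu].
\end{equation}

For $x\in\HH^n$, $n=2,3$, let $k_x$ be the probability measure given by a fixed smooth radial density supported in the unit ball about $x$. The map $x\mapsto k_x$ is smooth, Lipschitz and equivariant under all isometries. Fix $L$ equal to three times the larger of the two Lipschitz constants.

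\begin{defi}
A family on $M$ is adapted to $Z\in\T(S)$ if its restriction to $S$ is $L$-Lipschitz for a hyperbolic metric representing $Z$. For such a family we put
\[
\langle c,Z\rangle=\int_Mc[d\mu,d\mu,d\mu].
\]
We define $\langle c,Z',Z\rangle$ in the same way on $S\times[0,1]$, with a family adapted to $Z'$ at the bottom and to $Z$ at the top. Here $c$ consists of one cocycle for each component of $S$.
\end{defi}

Adapted families are obtained by pushing the measures $k_x$ forward from the universal cover of $Z$ by any equivariant measurable map to $\X$. By Lemma \ref{lem:homotopy} and Stokes' theorem, \emph{these pairings are well defined up to $O(\Vert c\Vert|\chi|)$}, and we use them only to that precision. They are unchanged when $c$ is pulled back. Stacking manifolds gives
\begin{equation}\label{eq:stack}
\begin{split}
\langle c,Z\rangle&=\langle c,Z'\rangle+\langle c,Z',Z\rangle+O(\Vert c\Vert|\chi|),\\
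\langle c,Z'',Z\rangle&=\langle c,Z'',Z'\rangle+\langle c,Z',Z\rangle+O(\Vert c\Vert|\chi|).
\end{split}
\end{equation}

\begin{lem}\label{lem:degree}
Let $\varphi\colon M_X\to[0,1]$ be smooth with compact support in $I(M_X)$. Then for every $Z\in\T(S)$,
\[
\langle\omega_\varphi,Z\rangle=\int_{M_X}\varphi\,\dvol+O(|\chi|).
\]
\end{lem}

\begin{proof}
Consider families whose values on the $i$-th boundary component of $\widetilde M$ are supported in $H_i^+$, for every $i$. Some of them are adapted to $Z$. Since $H_i^+$ is convex and $\varphi$ vanishes on it, $\omega_\varphi$ vanishes on $(H_i^+)^4$. By Lemma \ref{lem:homotopy}, all these families give the same integral.

To compute it, identify $M$ with a large compact core of $M_X$, and let $\mu_x$ be a radial bump of radius $t$ about $x$. The function $\omega_\varphi$ is smooth, and its mixed third derivative along the diagonal is the form $\varphi\,\dvol$. So the forms $\omega_\varphi[d\mu,d\mu,d\mu]$ converge uniformly to $\varphi\,\dvol$ as $t\to0$.
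\end{proof}

\section{Smearing with a boundary term}\label{sec:smear}

Let $N=\HH^3/\Gamma$ be any hyperbolic $3$-manifold. A cocycle $c$ on $\HH^3$ gives a smooth form
\[
\alpha_c=c[dk,dk,dk]
\]
on $N$, with $|\alpha_c|=O(\Vert c\Vert)$. If $c$ is defined on another $\Gamma$-space, we first pull it back to $\HH^3$ by some equivariant measurable map. The next estimate says that $\alpha_c$ obeys the sharp bound $\Vert c\Vert/v_3$ on average.

\begin{prop}\label{prop:smear}
For every compactly supported function $u$ of bounded variation on $N$,
\[
\Big|\int_Nu\,\alpha_c\Big|\leq\frac{\Vert c\Vert}{v_3}\int_N|u|+O(\Vert c\Vert)\int_N|\nabla u| .
\]
For the volume cocycle, $\alpha_\omega=\dvol$.
\end{prop}

\begin{proof}
By approximation we may assume that $u$ is smooth. Put $\eta=\Vert c\Vert\int|\nabla u|$. Let $G$ be the full isometry group of $\HH^3$, let $\sgn\colon G\to\{\pm1\}$ record orientation, and fix $o\in\HH^3$. Normalize the Haar measure so that $g\mapsto go$ carries it from $\Gamma\backslash G$ to the volume of $N$. Define
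\[
a(x_0,\ldots,x_3)=\int_{\Gamma\backslash G}\sgn(g)\,u(go)\,c(gx_0,\ldots,gx_3)\,dg .
\]
This is a cocycle for the trivial group, and $\Vert a\Vert\leq\Vert c\Vert\int|u|$. Since the Haar measure is right invariant, integrating $|\nabla u|$ along a geodesic gives $\int|u(gx)-u(go)|\,dg\leq d(o,x)\int|\nabla u|$. Substituting $gh^{-1}$ for $g$, we obtain
\begin{equation}\label{eq:almost}
\Vert h^*a-\sgn(h)a\Vert\leq\eta\,d(o,ho)\qquad\text{for all }h\in G .
\end{equation}

We draw two conclusions from \eqref{eq:almost}. First, write $\alpha_a=A\,\dvol$. By the equivariance of $k$,
\begin{equation}\label{eq:A}
A(o)=\int_Nu\,\alpha_c,\qquad |A(x)-A(o)|=O(\eta)\,d(o,x).
\end{equation}
Second, let $h$ be the reflection in a plane $\Pi$ within distance $b$ of $o$. The measures $k_x$ with $x\in\Pi$, and their derivatives along $\Pi$, are $h$-invariant. So the value of $a$ on linear combinations of such measures is at most $b\eta$ times the product of their norms. We call these values \emph{flat terms}.

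Now consider the cocycle
\[
e(x_0,\ldots,x_3)=a(k_{x_0},\ldots,k_{x_3})-\int_{[x_0,\ldots,x_3]}\alpha_a .
\]
Fix a universal $b$ such that, for every regular simplex centered at $o$, the centers of the faces and the midpoints of the edges are within distance $b$ of $o$. We claim that $e(x_0,\ldots,x_3)=O(\eta)$ in each of the following cases:
\begin{enumerate}
\item[(a)] the four points lie in a plane within distance $b$ of $o$;
\item[(b)] three of the points, say $x_1,x_2,x_3$, are within distance $b$ of $o$.
\end{enumerate}
In case (a) the integral vanishes and the other summand is a flat term.

In case (b) put $\nu_j=k_{x_j}$, $\Delta=[x_0,\ldots,x_3]$ and $T=[x_1,x_2,x_3]$. Every face of $\Delta$ has area at most $\pi$ and lies in a plane within distance $b$ of $o$, and the sides of $T$ have length at most $2b$. So flat terms integrate to $O(\eta)$ over any face of $\Delta$ and over any side of $T$. Writing $\approx$ for equality up to $O(\eta)$, we have
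\begin{align*}
\int_\Delta\alpha_a&=\int_{\partial\Delta}a[k-\nu_0,dk,dk]\approx\int_Ta[k-\nu_0,dk,dk]\approx\int_Ta[\nu_1-\nu_0,dk,dk]\\
&=\int_{\partial T}a[\nu_1-\nu_0,k-\nu_1,dk]\approx\int_{[x_2,x_3]}a[\nu_1-\nu_0,k-\nu_1,dk]\\
&\approx\int_{[x_2,x_3]}a[\nu_1-\nu_0,\nu_2-\nu_1,dk]=a(\nu_0,\nu_1,\nu_2,\nu_3).
\end{align*}
The equalities are Stokes' theorem. The four approximations discard the following flat terms, in order: the integrals over the three faces through $x_0$; the term $a[k-\nu_1,dk,dk]$ on $T$; the integrals over the two sides of $T$ through $x_1$; and the terms $a[\nu_1-\nu_2,k-\nu_2,dk]$ and $a[\nu_2-\nu_0,k-\nu_2,dk]$ on $[x_2,x_3]$. This proves the claim.

Let $\Delta$ be a positively oriented regular simplex centered at $o$, of any size. Use the cocycle identity for $e$ to insert first $o$, then the center $p$ of each face, and then the midpoint $q$ of each edge. This expresses $e(\Delta)$ as a sum of a fixed number of terms of the forms
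\[
\pm e(o,p,q,x),\quad \pm e(p,x,y,z),\quad \pm e(o,q,x,y),\quad \pm e(p,q,x,y),
\]
where $[x,y,z]$ is the face and $[x,y]$ is the edge in question. The first kind falls under (b) and the others under (a). Hence $e(\Delta)=O(\eta)$. The function $d(o,\cdot)$ is integrable over the regular ideal simplex centered at $o$, so \eqref{eq:A} gives
\begin{equation}\label{eq:regular}
\vol(\Delta)\,A(o)=a(k_{x_0},\ldots,k_{x_3})+O(\eta).
\end{equation}
The first term on the right has absolute value at most $\Vert c\Vert\int|u|$. Letting $\Delta$ grow to the ideal simplex proves the inequality.

Finally, $h^*\omega=\sgn(h)\omega$ for all $h\in G$. So $\alpha_\omega$ is a constant multiple of $\dvol$, and \eqref{eq:regular} holds for $a=\omega$ with $\eta=0$. As $\Delta$ grows, both $\vol(\Delta)$ and $\omega(k_{x_0},\ldots,k_{x_3})$ tend to $v_3$. The constant is therefore $1$.
\end{proof}

\begin{cor}\label{cor:pairing}
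For every cocycle $c$ and every $Z\in\T(S)$,
\[
\langle c,Z\rangle=\int_{C(M_Z)}\alpha_c+O(\Vert c\Vert|\chi|).
\]
In particular $|\langle c,Z\rangle|\leq V_C(M_Z)+O(|\chi|)$ whenever $\Vert c\Vert\leq v_3$, with equality for the volume cocycle of $M_Z$. The same statements hold for $\langle c,Z',Z\rangle$ and $Q(Z',Z)$.
\end{cor}

\begin{proof}
Extend the retraction in (F1), viewed as a map defined on $S$, to a Lipschitz homotopy equivalence $s\colon M\to M_Z$. Its degree is $1$ almost everywhere on $C(M_Z)$ and $0$ elsewhere. After an arbitrarily small smoothing of $s$, the family $x\mapsto k_{s(x)}$ is adapted to $Z$. Its form is $s^*\alpha_c$, which gives the formula. Now apply Proposition \ref{prop:smear} to the indicator function of $C(M_Z)$, whose total variation is at most $2\pi|\chi|$. The proof for $Q(Z',Z)$ is identical.
\end{proof}

\begin{cor}\label{cor:triangle}
$V(Z'',Z)\leq V(Z'',Z')+V(Z',Z)+O(|\chi|)$ for all $Z,Z',Z''\in\T(S)$.
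\end{cor}

\begin{proof}
Apply \eqref{eq:stack} and Corollary \ref{cor:pairing} to the volume cocycle of $Q(Z'',Z)$.
\end{proof}

\section{The inner part of the convex core}\label{sec:inner}

Fix $X\in\T(S)$ and write $Q=Q(\sigma(X),X)$. For $\delta>0$ put
\[
f_i=\max\{0,\,1-d(\cdot,H_i)/\delta\}.
\]
The family $(H_i)$ is locally finite, and $\partial C(Q)$ has area $4\pi|\chi|$. Therefore
\begin{equation}\label{eq:perimeter}
\lim_{\delta\to0}\int_{M_X}\sum_i|\nabla f_i|=4\pi|\chi| .
\end{equation}

\begin{theorem}\label{thm:inner}
For every $M$ as in Section \ref{sec:background} and every $X\in\T(S)$,
\[
\vol I(M_X)=v(M)+O(|\chi|).
\]
\end{theorem}

\begin{proof}
Let $\varphi$ be as in Lemma \ref{lem:degree}. That lemma and Corollary \ref{cor:pairing} give $\int\varphi\leq V_C(M_Z)+O(|\chi|)$ for every $Z$. Take the supremum over $\varphi$ and the infimum over $Z$. By (F2) and (F3), $\vol I(M_X)\leq v(M)+O(|\chi|)$.

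For the opposite inequality, note that $DM$ is aspherical. By \eqref{eq:duality} there is a cocycle $c$ on $\pi_1(DM)$, with $\Vert c\Vert\leq v_3$, whose value on $[DM]$ is at least $2v(M)-1$. The two inclusions of $M$ in $DM$ turn $c$ into two $\Gamma$-cocycles $c^\pm$. Let $\alpha^\pm$ be their forms on $M_X$. Evaluating $c$ with a family on $DM$ that is adapted to $X$ along $S$, we obtain from Corollary \ref{cor:pairing} that
\begin{equation}\label{eq:double}
\int_{C(M_X)}(\alpha^+-\alpha^-)\geq2v(M)-O(|\chi|).
\end{equation}

The two inclusions agree on $S$. Hence on each component of $Q$ the forms $\pi^*\alpha^\pm$ come from one cocycle and two $L$-Lipschitz families. By Lemma \ref{lem:homotopy}, $\pi^*(\alpha^+-\alpha^-)=d\theta$ with $|\theta|=O(1)$. Put
\[
t_i=\frac{f_i}{\max\{1,\sum_jf_j\}},\qquad\text{so that}\qquad\sum_i|\nabla t_i|\leq2\sum_i|\nabla f_i| .
\]
The functions $t_i$ descend to a compactly supported Lipschitz function $t$ on $Q$. For small $\delta$, \eqref{eq:perimeter} gives
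\[
\int_{M_X}\Big(\sum_it_i\Big)(\alpha^+-\alpha^-)=\int_Qt\,d\theta=-\int_Qdt\wedge\theta=O(|\chi|).
\]
As $\delta\to0$, the sum $\sum_it_i$ tends to the indicator function of $\pi(C(Q))$. So \eqref{eq:double} remains true with $I(M_X)$ in place of $C(M_X)$. The indicator function of $I(M_X)$ has total variation at most $6\pi|\chi|$, and Proposition \ref{prop:smear} gives
\[
\Big|\int_{I(M_X)}\alpha^\pm\Big|\leq\vol I(M_X)+O(|\chi|).
\]
Hence $2\vol I(M_X)\geq2v(M)-O(|\chi|)$.
\end{proof}

Let $m(p)$ be the number of indices $i$ with $p\in H_i$. It descends to $M_X$, where it counts the preimages of a point in $C(Q)$.

\begin{lem}\label{lem:overlap}
If $\Gamma$ acts freely on ordered pairs of distinct indices, then
\[
\int_{M_X}(m-1)_+\leq6\pi|\chi| .
\]
\end{lem}

\begin{proof}
Since the action is free, we can choose points $\xi_{ij}\in\partial\HH^3$ equivariantly for all $i\neq j$. Let $W_{ij}$ be the unit vector field pointing away from $\xi_{ij}$, which has divergence $2$. For a finite set $J$ of indices put
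\[
W_J=\frac1{|J|}\sum_{i,j\in J,\ i\neq j}W_{ij},\qquad W_\emptyset=0 .
\]
Then $\operatorname{div}W_J=2(|J|-1)_+$. If $|J|=n\geq1$, adding one index to $J$ changes $W_J$ by a vector of length at most $\frac{2n}{n+1}+\frac{n-1}{n+1}<3$. If $J$ is empty there is no change.

At a point $p$, choose $J$ at random by including each index $i$ independently with probability $f_i(p)$. Let $W(p)$ be the expected value of $W_J(p)$. This is an invariant Lipschitz vector field with compact support in $M_X$. It is affine in each $f_i$, with slope of length less than $3$, and $J$ always contains the indices $i$ with $p\in H_i$. Therefore
\[
\operatorname{div}W\geq2(m-1)_+-3\sum_i|\nabla f_i| .
\]
Integrate over $M_X$ and use \eqref{eq:perimeter}.
\end{proof}

\section{Extension of cocycles from the boundary}\label{sec:extension}

In this section $M$ is acylindrical. Let $K\subset\HH^3$ be the universal cover of $C(M_Y)$. It is the complement of disjoint open half-spaces, bounded by planes $P_i$. Let $\pr_i$ be the orthogonal projection to $P_i$.

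A half-space at distance $d$ from a point has visual probability $(1-\tanh d)/2\geq e^{-2d}/2$. Hence
\begin{equation}\label{eq:visual}
\sum_ie^{-2d(x,P_i)}\leq2\qquad\text{for }x\in K .
\end{equation}
Put $\psi=\sum_ie^{-3d(\cdot,P_i)}$. This is a continuous invariant function on $K$ with $\psi\leq2$, and unfolding gives
\begin{equation}\label{eq:psi}
\int_{C(M_Y)}\psi\leq2\pi|\chi|\int_0^\infty e^{-3t}\cosh^2t\,dt\leq2\pi|\chi| .
\end{equation}

We need an estimate for the projection of a simplex to one of the planes. Let $\rho_i(x,y)=\min\{1,d(\pr_ix,\pr_iy)\}$, which is a pseudo-metric.

\begin{lem}\label{lem:star}
Let $n\in\{3,4\}$, and let $p,x_1,\ldots,x_n\in K$ be such that every segment $[x_j,x_l]$, $j\neq l$, passes within distance $b$ of $p$. For each $i$, after relabeling the points $x_j$, there is $q\in[p,x_1]$ with
\[
\prod_{j\neq2}\rho_i(x_2,x_j)\leq C_b\,e^{-(n-2)d(p,q)-(n-1)d(q,P_i)},
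\]
where $C_b$ depends only on $b$.
\end{lem}

\begin{proof}
Along a geodesic segment $\gamma$ in $K$, the function $y(t)=\sinh d(\gamma(t),P_i)$ satisfies $y''=y$. If its minimum on the segment is at $t_0$, then
\begin{equation}\label{eq:sinh}
y(t)\geq y(t_0)\cosh(t-t_0).
\end{equation}
The derivative of $\pr_i$ has norm $1/\cosh d(\cdot,P_i)$. Integrating it along $[x,x']$ and using \eqref{eq:sinh}, we get $\rho_i(x,x')=O(e^{-d([x,x'],P_i)})$.

Put $d=d(p,P_i)$. If $d\leq1$, take $q=p$. Otherwise label the points so that $[p,x_1]$ comes closest to $P_i$ among the segments $[p,x_j]$. Let $q$ be its closest point to $P_i$ if that distance is at least $1$, and its first point at distance $1$ from $P_i$ if not. Applying \eqref{eq:sinh} to $[p,q]$, we find
\[
d(p,q)+d(q,P_i)\leq d+O(1),\qquad\rho_i(p,x_1)=O(e^{-d(q,P_i)}).
\]

Let $j\geq2$ and $r=d([p,x_j],P_i)$. There are points $q'\in[p,x_1]$ and $q''\in[p,x_j]$ within distance $r$ of $P_i$, and by convexity all of $[q',q'']$ is within distance $r$ of $P_i$. The Gromov product of $q'$ and $q''$ at $p$ is at most that of $x_1$ and $x_j$, which is at most $b$. So $[q',q'']$ passes within distance $b+O(1)$ of $p$, and $r\geq d-b-O(1)$. Thus $\rho_i(p,x_j)=O(e^{b-d})$.

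Since $d(q,P_i)\leq d$, the triangle inequality bounds the product in the statement by a constant times $e^{-(n-2)d-d(q,P_i)}$. The lower bound for $d$ found above finishes the proof.
\end{proof}

Suppose that we are given a $\Gamma_i$-invariant cocycle $c_i$ on $P_i$ for each $i$, with $\Vert c_i\Vert\leq v_3$, and that $\Gamma$ permutes these cocycles. For $x\in K$ let $\kappa_ix$ be the measure $k_{\pr_ix}$ on $P_i\cong\HH^2$. Define
\[
\widehat c_i(x_1,\ldots,x_4)=c_i(\kappa_ix_1,\ldots,\kappa_ix_4),\qquad \widehat c=\sum_i\widehat c_i .
\]

\begin{prop}\label{prop:extension}
The series converges absolutely and defines a cocycle on $K$ with the following properties.
\begin{enumerate}
\item There is a universal $C_0\geq1$ such that every geodesic simplex $\Delta\subset K$ satisfies
\[
|\widehat c(\Delta)|\leq C_0\Big(v_3-\vol\Delta+\int_\Delta\psi\Big).
\]
\item On $P_j$ we have $\widehat c=\widehat c_j+\delta\beta_j$, where $\beta_j$ is a measurable, alternating, $\Gamma_j$-invariant function of three points, $\Vert\beta_j\Vert=O(1)$, and $\delta$ is the coboundary.
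\end{enumerate}
\end{prop}

\begin{proof}
We have $\Vert\kappa_ix-\kappa_iy\Vert=O(\rho_i(x,y))$. Since $c_i$ is alternating, we may subtract $\kappa_ix_2$ from its other arguments. For any labeling of the points and any probability measure $\nu$ on $P_i$, this gives
\begin{align}
|c_i(\nu,\kappa_ix_1,\kappa_ix_2,\kappa_ix_3)|&=O\big(\rho_i(x_2,x_1)\rho_i(x_2,x_3)\big),\label{eq:three}\\
|\widehat c_i(x_1,\ldots,x_4)|&=O\big(\rho_i(x_2,x_1)\rho_i(x_2,x_3)\rho_i(x_2,x_4)\big).\label{eq:four}
\end{align}

Any triangle $[x_1,x_2,x_3]\subset K$ contains a point $p$ within a universal distance of its three sides. Apply Lemma \ref{lem:star} with $n=3$, and replace $q$ by a nearby point of $[p,x_1]$ at an integer distance $l$ from $p$. There are at most three such points for each $l$, and at each of them we can sum over $i$ by \eqref{eq:visual}. For arbitrary probability measures $\nu_i$ on $P_i$ we obtain
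\begin{equation}\label{eq:sum}
\sum_i|c_i(\nu_i,\kappa_ix_1,\kappa_ix_2,\kappa_ix_3)|=O\Big(\sum_{l\geq0}e^{-l}\Big)=O(1).
\end{equation}
Taking $\nu_i=\kappa_ix_4$ shows that the series converges absolutely and that $\Vert\widehat c\Vert=O(1)$. Each $\widehat c_i$ satisfies the cocycle identity and the sum is $\Gamma$-invariant, so $\widehat c$ is a cocycle.

To prove (2), use acylindricity to choose points $o_{ij}\in P_i$ equivariantly for all $i\neq j$. Regard them as point masses and put
\[
\beta_j(x_1,x_2,x_3)=\sum_{i\neq j}c_i(o_{ij},\kappa_ix_1,\kappa_ix_2,\kappa_ix_3).
\]
This function is $\Gamma_j$-invariant, and it is bounded by \eqref{eq:sum}. The cocycle identity for $c_i$ says that the coboundary of the $i$-th term is $\widehat c_i$.

It remains to prove (1). If $\vol\Delta\leq1/2$, it follows from $\Vert\widehat c\Vert=O(1)$, because $v_3>1$. Suppose that $\Delta=[x_1,\ldots,x_4]$ has larger volume. Its boundary has area at most $4\pi$, so its inradius $r$ satisfies $\vol\Delta\leq4\pi r\cosh^2r$. Hence $\Delta$ contains a ball $B(p,r_0)$ of a universal radius $r_0<1$. In the Klein model centered at $p$, every edge of $\Delta$ has Euclidean length at least $2\tanh r_0$. Its Euclidean midpoint therefore has norm at most $1/\cosh r_0$. So all the edges pass within a universal distance of $p$. By \eqref{eq:four} and Lemma \ref{lem:star}, for each $i$ there are a vertex $x$ and a point $q\in[p,x]$ with
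\begin{equation}\label{eq:term}
|\widehat c_i(\Delta)|=O\big(e^{-2d(p,q)-3d(q,P_i)}\big).
\end{equation}

We claim that the part of $\Delta$ within distance $3$ of $q$ has volume at least a universal multiple of $e^{-2d(p,q)}$. If $d(p,q)\leq2$, it contains $B(p,r_0)$. Otherwise put $\ell=d(p,x)$, and consider the cone from $x$ over the disk of radius $r_0$ at $p$ orthogonal to $[p,x]$. This cone lies in $\Delta$. Its cross-section at distance $t$ from $p$ has radius $r(t)$, where
\[
\tanh r(t)=\tanh r_0\,\frac{\sinh(\ell-t)}{\sinh\ell}.
\]
For $d(p,q)-2\leq t\leq d(p,q)-1$ we have $\ell-t\geq1$, so $r(t)$ is at least a universal multiple of $e^{-t}$. This proves the claim. Together with \eqref{eq:term} it gives $|\widehat c_i(\Delta)|=O\big(\int_\Delta e^{-3d(\cdot,P_i)}\big)$. Summing over $i$ proves (1).
\end{proof}

Property (1) says that $\widehat c$ can be large on a nearly regular simplex only if that simplex has some of its volume near $\partial K$. We can make room for $\widehat c$ by discarding volume near the boundary.

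\begin{prop}\label{prop:test}
There is a universal $\varepsilon>0$ with the following property. For every $Z\in\T(S)$ there is a cocycle $c$ with $\Vert c\Vert\leq v_3$ and
\[
\langle c,Z\rangle\geq v(M)+\varepsilon V(Y,Z)-O(|\chi|).
\]
\end{prop}

\begin{proof}
Let $c_i$ be the pullback to $P_i$, by an equivariant measurable map, of the volume cocycle of the corresponding component of $Q(Y,Z)$. We make one choice for each orbit of indices and translate it by $\Gamma$. Form $\widehat c$ as above.

By \eqref{eq:psi} there is a smooth function $\varphi$, with compact support in the interior $I(M_Y)$ of $C(M_Y)$, such that $0\leq\varphi\leq1-\psi/2$ and $\int\varphi\geq v(M)-2\pi|\chi|$. Put $\varepsilon=1/(2C_0)$, and define cocycles on $K$ by
\[
c^\pm=\omega_\varphi\pm\varepsilon\,\widehat c .
\]
By Proposition \ref{prop:extension}(1), every simplex $\Delta\subset K$ satisfies
\[
|c^\pm(\Delta)|\leq\vol\Delta-\frac12\int_\Delta\psi+\frac12\Big(v_3-\vol\Delta+\int_\Delta\psi\Big)\leq v_3 .
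\]
Corollary \ref{cor:pairing} gives $\langle c^\pm,Y\rangle\leq v(M)+O(|\chi|)$. By Lemma \ref{lem:degree}, both $\langle\omega_\varphi,Y\rangle$ and $\langle\omega_\varphi,Z\rangle$ equal $v(M)+O(|\chi|)$. Using the two signs, we conclude that
\[
\langle\widehat c,Y\rangle=O(|\chi|).
\]

Next we compute $\langle\widehat c,Y,Z\rangle$. On each component of $S\times[0,1]$ use a family $\mu$ supported in the corresponding plane $P_j$, and apply Proposition \ref{prop:extension}(2). The cocycles $\widehat c_j$ are pullbacks of the volume cocycle of $Q(Y,Z)$, so by Corollary \ref{cor:pairing} they contribute $V(Y,Z)+O(|\chi|)$ in total. The form of $\delta\beta_j$ is the differential of $\beta_j(\mu,d\mu,d\mu)$. By Stokes' theorem, these forms contribute $O(|\chi|)$.

Now \eqref{eq:stack} gives $\langle\widehat c,Z\rangle=V(Y,Z)+O(|\chi|)$, and $c=c^+$ has the required properties.
\end{proof}

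\section{Additivity of the renormalized volume}\label{sec:additivity}

\begin{theorem}\label{thm:main}
There is a universal constant $C$ with the following property. Let $M$ be a compact acylindrical hyperbolizable $3$-manifold whose boundary $S$ is nonempty, incompressible and contains no torus. Let $Y\in\T(S)$ be the point at which the convex core has totally geodesic boundary. Then for every $X\in\T(S)$,
\[
\big|V_R(M_X)-v(M)-V_R(Q(Y,X))\big|\leq C|\chi(S)|
\]
and
\[
V_C(Q(Y,\sigma(X)))\leq C|\chi(S)| .
\]
The first inequality also holds with $V_C$ in place of $V_R$.
\end{theorem}

\begin{proof}
Put $Z=\sigma(X)$, and consider on $M_X$ the function
\[
w=\mathbf 1_{C(M_X)}-m=\mathbf 1_{I(M_X)}-(m-1)_+ .
\]
Its total variation is at most $6\pi|\chi|$. By Theorem \ref{thm:inner} and Lemma \ref{lem:overlap},
\begin{equation}\label{eq:w}
\int|w|=v(M)+O(|\chi|),\qquad V_C(M_X)-V(Z,X)=\int w=v(M)+O(|\chi|).
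\end{equation}

Let $c$ be the cocycle that Proposition \ref{prop:test} provides for $Z$. The manifold $Q(Z,X)$ covers $M_X$. So \eqref{eq:stack} and Corollary \ref{cor:pairing} give
\[
\langle c,Z\rangle=\int_{C(M_X)}\alpha_c-\int_{C(Q(Z,X))}\pi^*\alpha_c+O(|\chi|)=\int_{M_X}w\,\alpha_c+O(|\chi|).
\]
By Proposition \ref{prop:smear} and \eqref{eq:w}, this is at most $v(M)+O(|\chi|)$. By the choice of $c$, it is at least $v(M)+\varepsilon V(Y,Z)-O(|\chi|)$. Therefore $V(Y,Z)=O(|\chi|)$, which is the second inequality.

Corollary \ref{cor:triangle}, used in both directions, now gives $V(Z,X)=V(Y,X)+O(|\chi|)$. Substituting in \eqref{eq:w}, we obtain
\[
V_C(M_X)=v(M)+V(Y,X)+O(|\chi|).
\]
By (F2) we may replace $V_C$ by $V_R$.
\end{proof}

Neither bound can be improved to $o(|\chi|)$. Skinning maps are not constant \cite{DK09}, so there is an $X$ with $\sigma(X)\neq Y$, and then $V(Y,\sigma(X))>0$. By the variation formula of \cite{KS08}, the differential at $X$ of $V_R(M_X)-V_R(Q(Y,X))$ is given by the difference of the Schwarzians on $X$ of $Q(\sigma(X),X)$ and $Q(Y,X)$. This is nonzero because the Bers embedding is injective. So each of the two left-hand sides is positive for some $X$. Since $H^1(M;\mathbb Z)\neq0$, the manifold $M$ has connected covers of every finite degree. They are acylindrical, and passing to one of them multiplies both sides of each inequality by the degree.

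\section{Consequences}\label{sec:consequences}

Let $N$ be a closed hyperbolic $3$-manifold and $\Sigma\subset N$ a closed, embedded, oriented, incompressible surface, possibly disconnected. Assume that the components of $\Sigma$ are quasifuchsian. This excludes only fibers and semi-fibers. Let $\pi\colon Q_\Sigma=Q(Z_-,Z_+)\to N$ be the union of the covers associated to the components of $\Sigma$. Let $M$ be $N$ cut along $\Sigma$, and let $v(M)$ be the sum of the values of $v$ on its components. If all of them are acylindrical, their structures with geodesic boundary induce two points $Y_-,Y_+\in\T(\Sigma)$, one from each side of $\Sigma$.

\begin{theorem}\label{thm:closed}
With this notation,
\[
\vol N=v(M)+\vol\pi(C(Q_\Sigma))+O(|\chi(\Sigma)|).
\]
If the components of $M$ are acylindrical, then
\[
\vol N=v(M)+V_R(Q(Y_-,Y_+))+O(|\chi(\Sigma)|).
\]
\end{theorem}

\begin{proof}
The lifts to $\HH^3$ of the components of $\Sigma$ are the edges of a tree, whose vertices are the lifts of the components of $M$. For an edge $e$, let $H_e$ be the convex hull of its limit circle. Since the edge groups are quasifuchsian, the stabilizer of a vertex $z$ gives a convex co-compact structure on a component of $M$. The components of its domain of discontinuity correspond to the edges $e$ at $z$, each being the side of the limit circle of $e$ that faces away from $z$. Let $I_z\subset\HH^3$ be the lift of the inner part of this structure.

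We claim that $\HH^3\setminus\bigcup_eH_e$ is the disjoint union of the sets $I_z$. A point of $I_z$ avoids the hulls of the closed disks just described, and every $H_e$ lies in one of those hulls. Conversely, let $p$ lie in no $H_e$, and direct each edge $e$ toward the side of $H_e$ that contains $p$. Then $p\in I_z$ exactly when all edges at $z$ point toward $z$. At most one edge points away from any vertex, because different components of a domain of discontinuity face disjoint components of the complement of the convex hull. There is also no infinite directed path. Indeed, the lifts of $\Sigma$ along such a path would leave every compact set and eventually have $p$ on their near side, while each is at uniformly bounded Hausdorff distance from its hull. So there is exactly one vertex toward which all adjacent edges point, and the claim follows.

Thus $N\setminus\pi(C(Q_\Sigma))$ is the disjoint union of the inner parts of the covers associated to the components of $M$. Theorem \ref{thm:inner} gives the first formula.

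Now let the components of $M$ be acylindrical. An element that fixes two distinct edges of the tree fixes two distinct edges at a common vertex, and so is trivial. The proof of Lemma \ref{lem:overlap} therefore applies to the family $(H_e)$ in $N$, and yields
\[
\vol\pi(C(Q_\Sigma))=V(Z_-,Z_+)+O(|\chi(\Sigma)|).
\]
The surfaces $Z_-$ and $Z_+$ are the skinning images for the pieces on the negative and the positive side of $\Sigma$. Summing Theorem \ref{thm:main} over the pieces gives $V(Y_-,Z_-)+V(Y_+,Z_+)=O(|\chi(\Sigma)|)$. The second formula now follows from Corollary \ref{cor:triangle} and (F2).
\end{proof}

Let $d_{\T}$ be the Teichm\"uller distance, taken as the maximum over components. By \cite{KMc18} and (F2), $V(Z_-,Z_+)=O\big(|\chi(\Sigma)|(1+d_{\T}(Z_-,Z_+))\big)$. Combining this with Theorem \ref{thm:closed} shows that the inequality of \cite{AST07} is sharp, up to a multiple of the area, for surfaces whose quasifuchsian distortion is bounded.

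\begin{cor}
There is a universal $C$ such that for all $N$ and $\Sigma$ as above,
\[
v(M)\leq\vol N\leq v(M)+C|\chi(\Sigma)|\big(1+d_{\T}(Z_-,Z_+)\big).
\]
\end{cor}

The next consequence is a purely topological inequality.

\begin{cor}
Let $M$ be as in Theorem \ref{thm:main}, with $S$ connected. Let $f$ be any mapping class of $S$, and let $T_f$ be its mapping torus. Then
\[
\Vert M\cup_f\overline M\Vert\geq\Vert DM\Vert+\Vert T_f\Vert-O(|\chi(S)|).
\]
\end{cor}

\begin{proof}
The manifold $N=M\cup_f\overline M$ is hyperbolic by Thurston's theorem, and $S$ is not a fiber or a semi-fiber in it. By Theorem \ref{thm:closed} and (F2),
\[
v_3\Vert N\Vert=v_3\Vert DM\Vert+V(Y,fY)+O(|\chi|).
\]
Apply \eqref{eq:duality} to $T_f$, with a family that is adapted to $Y$ along one fiber, and cut along that fiber. Corollary \ref{cor:pairing} gives $v_3\Vert T_f\Vert\leq V(Y,fY)+O(|\chi|)$.
\end{proof}

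Finally, Brock \cite{Bro03} bounds the Weil--Petersson distance between $Y$ and $Z$ by a linear function of $V(Y,Z)$, with constants depending only on $S$. So the second inequality of Theorem \ref{thm:main} also has the following consequence.

\begin{cor}
For $M$ as in Theorem \ref{thm:main}, the Weil--Petersson diameter of the image of the skinning map is bounded by a constant that depends only on the topology of $\partial M$.
\end{cor}

\end{document}
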